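\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Algebraic graphs, piecewise linearization, and Zarankiewicz's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fox, Pach, Sheffer, Suk, and Zahl bounded the number of edges in a $K_{s,s}$-free semi-algebraic graph with vertex classes in $\RR^a$ and $\RR^b$, and they asked whether their bound is tight. We show that for graphs defined by polynomial equations, with $a,b\geq 2$, it is tight only when $a=b=2$. In every other case we obtain a power saving, and for a range of parameters we determine the correct exponents. The proof cuts hypersurfaces into pieces that mostly intersect as hyperplanes do.

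It follows that the classical $O(n^{2d/(d+1)})$ bound for $K_{s,s}$-free point-hyperplane incidences is not tight in any dimension $d\geq 3$, and that $n$ points in $\RR^3$ span $O(n^{133/89+\eps})$ unit distances. In contrast, when inequalities are allowed and $a=b$, the exponent of Fox et al.\ is optimal.
\end{abstract}

\section{Introduction}

Fix integers $a,b\geq 2$. Let $X\subset\RR^a$ be a set of $m$ points and let $Y\subset\RR^b$ be a set of $n$ points. A real polynomial $f$ of degree at most $t$ defines a bipartite graph $G$, in which $x\in X$ and $y\in Y$ are adjacent when
\begin{equation}
f(x,y)=0.
\end{equation}
We call $G$ \emph{algebraic} of complexity $t$. A system of equations can be put in this form by summing squares. If adjacency is given by a Boolean combination of at most $t$ polynomial inequalities of degree at most $t$, we call $G$ \emph{semi-algebraic}. The following graphs are algebraic, with $a=b=d$:
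\begin{itemize}
\item the incidence graph of a set of points and a set of non-vertical hyperplanes in $\RR^d$;
\item the unit distance graph between two sets of points in $\RR^d$.
\end{itemize}

Zarankiewicz's problem asks how large the number of edges $e(G)$ can be if $G$ contains no $K_{s,s}$. Fox, Pach, Sheffer, Suk, and Zahl \cite{FPSSZ} proved that every $K_{s,s}$-free semi-algebraic graph satisfies
\begin{equation}\label{FPSSZ}
e(G)\lesssim m^{\frac{b(a-1)}{ab-1}+\eps}\,n^{\frac{a(b-1)}{ab-1}}+m+n.
\end{equation}
Throughout, $\eps>0$ is arbitrary, and the constant implicit in $\lesssim$ may depend on $a,b,s,t,$ and $\eps$. Tidor and Yu \cite{TY} later removed the $\eps$. When $a=b=d$ and $m=n$, the exponent is $2d/(d+1)$.

Fox et al.\ asked whether \eqref{FPSSZ} is tight. For $a=b=2$ it is, because the Szemer\'edi--Trotter theorem is sharp. For points and hyperplanes the question is older. There the bound $O((mn)^{d/(d+1)}+m+n)$ is due to Apfelbaum and Sharir \cite{AS}, who refined work of Brass and Knauer \cite{BK}. The constructions in \cite{BK,SudT} fall short of it for every $d\geq3$. We will answer the question for algebraic graphs in all dimensions, and for semi-algebraic graphs when $a=b$. The two answers are different.

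Some special cases of \eqref{FPSSZ} have been improved before. When one vertex class lies in the plane, one can cut curves into pseudo-segments. This method began with Tamaki and Tokuyama \cite{TT}, and Sharir and Zahl \cite{SZ} extended it to all algebraic plane curves; see \cite{Fewer} for recent progress on circles. By cutting circles in space, Zahl \cite{Z19} lowered the exponent for unit distances in $\RR^3$ from $3/2$ to $295/197$. We know of no previous improvement for general algebraic graphs with $a,b\geq 3$.

Another special case appears in Zahl's work on sphere tangencies \cite{Z20}. There $a=b=4$, so \eqref{FPSSZ} gives the exponent $8/5$. Zahl obtains $3/2$ by using Lie's line-sphere correspondence to trade spheres for linear objects, which obey stronger incidence theorems. Complete bipartite subgraphs then come from special families, such as pencils, which are treated separately. Our argument has a similar outline. A general polynomial $f$ admits nothing like Lie's map, and we use a piecewise, topological linearization. We cut the hypersurfaces $\{f(x,\cdot)=0\}$ into pieces so that most $b$-tuples of pieces, like $b$ independent hyperplanes, share at most one point.

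The next example shows the best that one could hope to prove.

\begin{example}\label{gridExample}
Suppose $a\geq b$, and regard $\RR^b$ as a subspace of $\RR^a$. Let $p$ be prime and let $U$ be a positive integer. Let $V\subset\{0,\ldots,p-1\}^{b-1}$ consist of the $p$ vectors $(i,i^2,\ldots,i^{b-1})$ reduced modulo $p$. Writing $[N]=\{1,\ldots,N\}$, put
\[
X=V\times[bUp],\qquad Y=[U]^{b-1}\times[2bUp],
\]
and join $(v,c)$ to $(u,z)$ when $z=u\cdot v+c$. This graph has $bU^bp^2$ edges, which is comparable to
\begin{equation}\label{linearBound}
m^{\frac{b}{2b-1}}n^{\frac{2b-2}{2b-1}}.
\end{equation}
If distinct points $(u,z),(u',z')$ have a common neighbor $(v,c)$, then $u\neq u'$ and $(u-u')\cdot v=z-z'$. Divide by the greatest common divisor of the entries of $u-u'$ and reduce modulo $p$. This leaves at most $b-1$ choices for $v$, and $v$ determines $c$. Thus the graph is $K_{b,b}$-free. Up to constant factors, all sizes $m^{1/2}\leq n\leq m^b$ occur. Constructions of this kind appear in \cite{BK,Sheffer}.
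\end{example}

Our main result says that \eqref{linearBound} is the truth when $n$ is a large enough power of $m$, and that \eqref{FPSSZ} can be improved in the remaining range as well. Define
\begin{equation}\label{exponents}
q=2a(b-1)+1,\qquad \lambda=b-\frac{2b-1}{q},\qquad \theta=\frac{b-1}{ab-1+\frac{a-2}{q-2}}.
\end{equation}

\begin{thm}\label{mainThm}
Let $G$ be a $K_{s,s}$-free algebraic graph of complexity $t$, with vertex classes of sizes $m$ and $n$ in $\RR^a$ and $\RR^b$.
\begin{itemize}
\item If $m^{\lambda}\leq n\leq m^b$, then $e(G)\lesssim m^{\frac{b}{2b-1}+\eps}n^{\frac{2b-2}{2b-1}}$.
\item If $m^{1/a}\leq n\leq m^{\lambda}$, then $e(G)\lesssim m^{1+\eps}(n^a/m)^{\theta}$.
\end{itemize}
\end{thm}

\begin{rem}
Outside the range $m^{1/a}<n<m^b$, the linear terms dominate \eqref{FPSSZ}. Apart from the $\eps$, the main term of \eqref{FPSSZ} equals both $n(m^b/n)^{(a-1)/(ab-1)}$ and $m(n^a/m)^{(b-1)/(ab-1)}$. When $a\geq 3$ we have
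\[
\frac1{2b-1}<\frac{a-1}{ab-1}\qquad\text{and}\qquad\theta<\frac{b-1}{ab-1}.
\]
Thus Theorem \ref{mainThm} saves a power of $m$ whenever $n=m^\gamma$ with $1/a<\gamma<b$, and this power does not depend on $s$ or $t$. If $a=2$ and $b\geq3$, exchange $X$ and $Y$. Hence \eqref{FPSSZ} is tight for algebraic graphs only when $a=b=2$. By Example \ref{gridExample}, the first bound in Theorem \ref{mainThm} is sharp up to the $\eps$ whenever $a,s\geq b$ and $t\geq 2$.
\end{rem}

\begin{cor}\label{balancedCor}
Let $d\geq3$ and $\delta_d=\frac{d-2}{2d^2-2d-1}$. A $K_{s,s}$-free algebraic graph between two sets of $n$ points in $\RR^d$ satisfies
\[
e(G)\lesssim n^{1+\frac{(d-1)^2}{d^2-1+\delta_d}+\eps}.
\]
In particular, this holds for $K_{s,s}$-free incidence graphs of $n$ points and $n$ hyperplanes in $\RR^d$.
\end{cor}

Three distinct unit spheres in $\RR^3$ have at most two common points, so the case $d=3$ has the following consequence.

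\begin{cor}
A set of $n$ points in $\RR^3$ spans $O_\eps(n^{133/89+\eps})$ unit distances.
\end{cor}

For comparison, $133/89=1.4943\ldots$, while the exponent in \cite{Z19} is $1.4974\ldots$. For points and planes no linearization is needed. Pencils of planes correspond to lines, and counting these with the Guth--Katz theorem gives a larger saving.

\begin{thm}\label{planesThm}
If the incidence graph of $n$ points and $n$ planes in $\RR^3$ is $K_{s,s}$-free, then it has $O_{s,\eps}(n^{25/17+\eps})$ edges.
\end{thm}

We do not determine the optimal exponent for algebraic graphs when $m=n$. For points and planes, Example \ref{gridExample} and Theorem \ref{planesThm} place it between $7/5$ and $25/17$.

Finally, Corollary \ref{balancedCor} fails once inequalities are allowed.

\begin{thm}\label{slabThm}
Let $d\geq 2$ and $s\geq d+2$. For every $n$ there is a $K_{s,s}$-free semi-algebraic graph of complexity $2$, between two sets of $n$ points in $\RR^d$, with
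\[
e(G)\gtrsim n^{2-\frac{2}{d+1}\cdot\frac{s}{s-d-1}}.
\]
Thus no exponent smaller than $2d/(d+1)$ is valid for all $s$.
\end{thm}

The example consists of random points and thin slabs. It adapts the construction behind Chazelle's lower bound for range searching \cite{Chazelle}.

\section{A piecewise linearization}

This section develops the piecewise linearization. We write
\[
S_x=\{y\in\RR^b\colon f(x,y)=0\},
\]
and we write $S_x^{\CC}$ for the set of complex solutions of the same equation.

\subsection{Semi-algebraic sets}

Let $\tau\geq2$. A subset of $\RR^N$ has \emph{complexity} at most $\tau$ if it is a Boolean combination of sign conditions on at most $\tau$ polynomials of degree at most $\tau$. A set $T$ \emph{crosses} a set $\sigma$ if $\sigma$ meets both $T$ and its complement. We need four standard facts. In the first three, the implicit constants depend only on $N$.

\begin{itemize}
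\item[(F1)] \emph{Cylindrical decomposition} \cite[Chapters 5 and 11]{BPR}. A set of complexity $\tau$ is a disjoint union of $\tau^{O(1)}$ cylindrical cells of complexity $\tau^{O(1)}$. Its connected components and coordinate projections also have complexity $\tau^{O(1)}$. A cylindrical cell of dimension $e$ is connected, and some coordinate projection maps it homeomorphically onto an open subset of $\RR^e$. If $\Omega$ is the projection of a cell $K$ to the first $b$ coordinates, then for some $h\geq0$ there is a homeomorphism $K\to\Omega\times(0,1)^h$ that commutes with projection to $\Omega$.

\item[(F2)] \emph{Counting components} \cite{BB}. The sign conditions on $u$ polynomials of degree at most $E$ have $O(u^{O(1)}E^N)$ connected components in $\RR^N$. They have $(u\tau)^{O(1)}E^{N-1}$ connected components on the zero set of a nonzero polynomial of degree at most $\tau$.

\item[(F3)] \emph{Polynomial partitioning} \cite{GK}. If $Q\subset\RR^N$ is finite and $E\geq1$, there is a nonzero polynomial $g$ of degree at most $E$ such that each component of $\RR^N\setminus Z(g)$ contains $O(|Q|/E^N)$ points of $Q$.

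\item[(F4)] \emph{Hardt triviality} \cite{Hardt}. If $W\subset\RR^M\times\RR^N$ is semi-algebraic, then $\RR^M$ has a finite semi-algebraic partition with the following property. For each member $T$ there is a set $F$ and a homeomorphism $W\cap(T\times\RR^N)\to T\times F$ that commutes with projection to $T$.
\end{itemize}

\subsection{Partitions with simple regions}

The next lemma is a variant of the multilevel partitions in \cite{MP,TY}. We need regions that are connected and have very low complexity, and we need to control their products, so we give a proof.

\begin{lem}\label{partitionLem}
Given $N,k\geq 1$ and $\eps>0$, there is a constant $C$ with the following property. Let $P\subset\RR^N$ be finite and let $r\geq1$. Then $P$ can be divided into at most $C$ classes, each class can be divided into parts, and each part can be assigned a connected semi-algebraic set containing it (its \emph{region}), so that:
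\begin{itemize}
\item[(i)] there are at most $Cr^{N+\eps}$ parts, each of size at most $C(|P|r^{-N}+1)$;
\item[(ii)] each region has complexity at most $Cr^{\eps}$;
\item[(iii)] if $T\subset\RR^{Nk}$ has complexity at most $\tau$, then in each class there are at most $C\tau^Cr^{Nk-1+\eps}$ $k$-tuples of parts for which $T$ crosses the product of the regions.
\end{itemize}
\end{lem}

\begin{proof}
In this proof, $A$ denotes exponents that depend only on $N$ and $k$ and may change from line to line. Let $\eta>0$ be small in terms of $N,k,\eps$. The constants in $\lesssim$ may depend on $\eta$. Put $E_e=r^{\eta^e}$ for $1\leq e\leq N$.

A \emph{chart} of dimension $e$ is a cylindrical cell $V\subset\RR^N$, together with a coordinate projection $\pi$ that maps $V$ homeomorphically onto an open subset of $\RR^e$. We build a tree. Each node has a point set $Q$, a connected region $\sigma$, and a chart $V$, with $Q\subset\sigma\subset V$. It also has a scale $\rho$. At the root, $Q=P$, $\sigma=V=\RR^N$, and $\rho=1$.

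A node is a leaf if $\rho\geq r$ or if $V$ is a point. Otherwise let $e=\dim V$ and $E=E_e$, and apply (F3) to $\pi(Q)\subset\RR^e$ to obtain $g$. The node has two kinds of children.
\begin{itemize}
\item For each component $\sigma'$ of $\sigma\setminus Z(g\circ\pi)$, divide $Q\cap\sigma'$ as evenly as possible into $\lceil E^{N-e}\rceil$ sets. Each set gives a child with region $\sigma'$, chart $V$, and scale $\rho E$. It has $\lesssim |Q|/E^N+1$ points.
\item Decompose $\sigma\cap Z(g\circ\pi)$ into cylindrical cells $V'$, which have dimension less than $e$. Each gives a child with point set $Q\cap V'$, region and chart $V'$, and scale $\rho$.
\end{itemize}
A path from the root has at most $\eta^{-N}+1$ steps of the first kind and at most $N$ of the second kind. Every scale is at most $r^{1+\eta}$.

The parts are the nonempty point sets at the leaves. Two parts belong to the same class if the sequences of chart dimensions along their paths agree. Thus there are $\lesssim1$ classes, and the parts have the size claimed in (i).

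We next bound complexities. Each region is a component of $V\setminus Z(g^*\circ\pi)$, where $g^*$ is the product of the partitioning polynomials used along its path since $V$ was created. We have $\deg g^*\lesssim E_e$. So if $V$ has complexity $\lesssim E_e$, then (F1) shows that the regions in $V$, and the charts created from them, have complexity $\lesssim E_e^A$. Since $E_{e+1}=E_e^\eta$, downward induction on $e$ shows that charts of dimension $e\geq1$ have complexity $\lesssim E_e^{A\eta}\leq E_e$. Hence all regions have complexity $\lesssim r^{A\eta}$.

By (F1), a node has $\lesssim r^{A\eta}$ children of the second kind. Applying (F2) in $\RR^e$ to $gg^*$ and the polynomials defining $\pi(V)$, we see that it has $\lesssim E^{N+A\eta}$ children of the first kind. Therefore there are $\lesssim r^{N+A\eta}$ leaves.

For (iii), fix a class. At each depth, consider the $k$-tuples of ancestors of its parts, and call a tuple crossed if $T$ crosses the product of its regions. Regions are nested, so the parents of a crossed tuple form a crossed tuple. A step of the second kind multiplies the number of crossed tuples by $\lesssim r^{A\eta}$.

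For a step of the first kind, fix a tuple of parents. Their charts $V_1,\ldots,V_k$ have a common dimension $e$. The projection of $T\cap(V_1\times\cdots\times V_k)$ to $\RR^{ek}$ has complexity $\lesssim\tau^AE^{A\eta}$. Its boundary therefore lies in $Z(h)$, for a nonzero polynomial $h$ of degree $\lesssim\tau^AE^{A\eta}$. A product of children's regions projects homeomorphically onto a component of
\[
\prod_{i=1}^k\big(\pi_i(V_i)\setminus Z(g_ig_i^*)\big).
\]
If the product is crossed, this component meets $Z(h)$. By (F2), there are $\lesssim\tau^AE^{ek-1+A\eta}$ such components, and each accounts for $\lesssim E^{(N-e)k}$ tuples of children. So the step multiplies the count by $\lesssim\tau^AE^{Nk-1+A\eta}$.

Multiplying over the boundedly many steps gives $\lesssim\tau^Cr^{Nk-1+A\eta}$ crossed tuples of leaves. Choose $\eta$ so that $A\eta\leq\eps$.
\end{proof}

\subsection{Sheets}

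Apply (F4) to the set
\[
W=\{(x_1,\ldots,x_b,y)\in\RR^{ab}\times\RR^b\colon f(x_1,y)=\cdots=f(x_b,y)=0\},
\]
and let $\mathcal T$ be the resulting partition of $\RR^{ab}$. We may take the number and the complexity of its members to be bounded in terms of $a,b,t$. To see this, include the coefficients of $f$ among the base variables before applying (F4), and then specialize them.

\begin{defn}
A tuple $(\sigma_1,\ldots,\sigma_b)$ of semi-algebraic subsets of $\RR^a$ is \emph{good} if $\sigma_1\times\cdots\times\sigma_b$ lies in a single member of $\mathcal T$.

For a semi-algebraic set $\sigma\subset\RR^a$, use (F1) to decompose $\{(y,x)\in\RR^b\times\sigma\colon f(x,y)=0\}$ into cylindrical cells, with the $y$ coordinates listed first. These cells are the \emph{sheets} of $\sigma$. The \emph{shadow} of a sheet is its projection to $\RR^b$.
\end{defn}

If $\sigma$ has complexity $\tau$, then it has $\tau^{O(1)}$ sheets, and their shadows have complexity $\tau^{O(1)}$. For $x\in\sigma$, the sheets $K$ of $\sigma$ cut $S_x$ into the pieces $K(x)=\{y\colon (y,x)\in K\}$. The next lemma is the reason for cutting in this way.

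\begin{lem}\label{sheetLem}
Let $(\sigma_1,\ldots,\sigma_b)$ be good. For each $i$, let $x_i\in\sigma_i$ and let $K_i$ be a sheet of $\sigma_i$. Let $\omega\subset\RR^b$ be a connected set that lies in the shadow of every $K_i$. Then
\[
\omega\cap K_1(x_1)\cap\cdots\cap K_b(x_b)
\]
meets at most one connected component of $S_{x_1}\cap\cdots\cap S_{x_b}$.
\end{lem}

\begin{proof}
Consider the set
\[
U=\{(\xi_1,\ldots,\xi_b,y)\colon y\in\omega,\ (y,\xi_i)\in K_i\text{ for each }i\}.
\]
By (F1), each $K_i$ is the product of its shadow with an open cube, compatibly with the projection to $\RR^b$. Hence $U$ is homeomorphic to the product of $\omega$ with an open cube, and so it is connected.

Choose $T\in\mathcal T$ containing $\sigma_1\times\cdots\times\sigma_b$. Then $U\subset W\cap(T\times\RR^b)\cong T\times F$, and the image of $U$ in $F$ lies in one component of $F$. The map to $F$ restricts to a homeomorphism on the fiber over $(x_1,\ldots,x_b)$, and this fiber is $S_{x_1}\cap\cdots\cap S_{x_b}$. So $U$ meets at most one component of the fiber.
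\end{proof}

\subsection{Pencils}

Lemma \ref{sheetLem} is useful when the components in question are single points. This can fail if many hypersurfaces share a curve. We now show that such families affect few points of $Y$. This is the only step that needs $G$ to be algebraic.

\begin{defn}
A \emph{pencil} is a set of at least $s$ points $x\in X$ whose varieties $S_x^\CC$ contain a common irreducible variety $\Gamma$ of positive dimension. We call $\Gamma$ a \emph{base} of the pencil. Let $Y_0$ be the set of points of $Y$ that lie on a base of some pencil.
\end{defn}

\begin{lem}\label{pencilLem}
If $G$ is $K_{s,s}$-free, then $|Y_0|\lesssim m^{b-1}$.
\end{lem}

\begin{proof}
Let $M$ be a pencil with base $\Gamma$, and set $\Gamma_0=\CC^b$. If $\Gamma_i\not\subset S_x^\CC$ for some $x\in M$, let $\Gamma_{i+1}$ be an irreducible component of $\Gamma_i\cap S_x^\CC$ that contains $\Gamma$. The dimension falls at each step and stays positive. So after at most $b-1$ steps we reach a variety $\Gamma^*\supset\Gamma$ that lies in $S_x^\CC$ for every $x\in M$.

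Since $G$ is $K_{s,s}$-free, $\Gamma^*$ contains fewer than $s$ points of $Y$. By B\'ezout's inequality there are $\lesssim m$ choices at each step. Hence only $\lesssim m^{b-1}$ varieties $\Gamma^*$ arise, as $M$ and $\Gamma$ vary.
\end{proof}

\begin{lem}\label{isolateLem}
Let $y,y'\in Y\setminus Y_0$, and let $M\subset X$ be a set of more than $st^b$ common neighbors of $y$ and $y'$. If $x_1\in M$ and $S_{x_1}\neq\RR^b$, then there are $x_2,\ldots,x_b\in M$ such that $y$ and $y'$ are both isolated points of $S_{x_1}^\CC\cap\cdots\cap S_{x_b}^\CC$.
\end{lem}

\begin{proof}
Suppose that every irreducible component of $S_{x_1}^\CC\cap\cdots\cap S_{x_i}^\CC$ through $y$ or $y'$ has dimension at most $b-i$. This holds for $i=1$. There are at most $t^i$ such components. Since $y,y'\notin Y_0$, each one of positive dimension lies in $S_x^\CC$ for fewer than $s$ points $x$. If $i<b$, choose $x_{i+1}\in M$ so that $S^\CC_{x_{i+1}}$ contains none of these positive-dimensional components. The hypothesis then holds for $i+1$, and the case $i=b$ is the lemma.
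\end{proof}

\section{Incidence geometry of sheets}

We now prove Theorem \ref{mainThm}. Fix $\eps>0$, and write $A\lessapprox B$ if $A\lesssim(mn)^{c\eps}B$, where $c$ depends only on $a$ and $b$. It suffices to prove our bounds in this form. Throughout, $G$ is $K_{s,s}$-free.

With $\alpha=\frac{b(a-1)}{ab-1}$, the main term of \eqref{FPSSZ} is $m^\eps(mn^{1-1/b})^\alpha n^{1-\alpha}$. So for all $X'\subset X$ and $Y'\subset Y$, the number of edges between $X'$ and $Y'$ satisfies
\begin{equation}\label{weakBound}
e(X',Y')\lessapprox |X'||Y'|^{1-1/b}+|Y'|.
\end{equation}

\begin{lem}\label{containedLem}
Apply Lemma \ref{partitionLem} to $Y$ with $k=1$ and with parameter $D$ in place of $r$, where $1\leq D^b\leq n$. Then there are $\lessapprox mD^{b-1}+n$ edges $(x,y)$ for which $S_x$ contains the region of $y$.
\end{lem}

\begin{proof}
If a part has at least $s$ points, then its region lies in $S_x$ for fewer than $s$ points $x$. Such parts contribute at most $sn$ edges. The other parts contain $\lessapprox D^b$ points in total, and we apply \eqref{weakBound} to these points.
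\end{proof}

The heart of the argument is the following estimate. In it, $m$ and $n$ are real numbers that bound the sizes of the vertex classes.

\begin{prop}\label{keyProp}
Let $m\geq1$, let $1\leq j\leq m^{1/q}$, and let $n=m^b/j^{2b-1}$. If $G$ is a $K_{s,s}$-free algebraic graph with $|X|\leq m$ and $|Y|\leq n$, then $e(G)\lessapprox jn$.
\end{prop}

\begin{proof}
Set $D=m/j^2$ and $r=j^{2b-2}$. Since $j^q\leq m$ and $q\geq5$, we have
\begin{equation}\label{parameters}
mD^{b-1}=\frac{m^b}{r}=jn,\qquad \frac{n}{D^b}=j\leq D,\qquad r^a=j^{q-1}\leq jD\leq m.
\end{equation}

Apply Lemma \ref{partitionLem} to $Y$ with $k=1$, parameter $D$, and exponent $\eps$. Let $C$ be the resulting constant. Then apply it to $X$ with $k=b$, parameter $r$, and exponent $\eps'=\eps/(C+1)$. There are $\lesssim1$ classes, so we may assume that each of $X$ and $Y$ is a single class. We have the following.
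\begin{itemize}
\item The parts of $Y$ have size $\lesssim j$, and each $S_x$ crosses the regions of $\lessapprox D^{b-1}$ of them.
\item There are $\lessapprox r^a$ parts of $X$, each of size $\lesssim m/r^a$.
\item Each region of $X$ has $\lesssim r^{O(\eps')}$ sheets, whose shadows have complexity $\lesssim r^{O(\eps')}$. By the choice of $\eps'$, these shadows together cross the regions of $\lessapprox D^{b-1}$ parts of $Y$.
\end{itemize}
Call $(x_1,\ldots,x_b)\in X^b$ \emph{bad} if the corresponding tuple of regions is not good. In that case some member of $\mathcal T$ crosses the product of the regions. By Lemma \ref{partitionLem}(iii), the number of bad tuples is
\begin{equation}\label{badTuples}
\lessapprox r^{ab-1}(m/r^a)^b=m^b/r=jn.
\end{equation}

We begin by discarding three sets of edges. First, discard the edges that meet $Y_0$. By Lemma \ref{pencilLem} and \eqref{weakBound}, their number is
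\[
\lessapprox m^{b-1+1/b}\leq m^{b-1/a}\leq m^b/r=jn.
\]
Second, discard the edges $(x,y)$ for which $S_x$ contains the region of $y$. By Lemma \ref{containedLem} there are $\lessapprox jn$ of these.

Third, discard $(x,y)$ if the region of $y$ is crossed by the shadow of some sheet of the region of $x$. For each part of $X$, this concerns a set of $\lessapprox D^{b-1}j=n/D$ points $y$. We have $n/D\leq D^b$ by \eqref{parameters}. So \eqref{weakBound} bounds the number of these edges by
\[
\lessapprox r^a\Big(\frac{m}{r^a}D^{b-1}+\frac nD\Big)\leq 2jn.
\]

Let $e'$ be the number of remaining edges. Give each remaining edge $(x,y)$ a label consisting of three items: the point $x$, the part containing $y$, and the sheet $K$ of the region of $x$ with $y\in K(x)$. Because of the second discard, $S_x$ crosses the region of $y$. Hence $\lessapprox mD^{b-1}=jn$ labels are used. Because of the third discard, the region of $y$ lies in the shadow of $K$.

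For distinct $y,y'$ in the same part, let $M(y,y')$ be the set of $x$ such that $(x,y)$ and $(x,y')$ are remaining edges with the same label. A label used by $h$ edges gives $h(h-1)\geq h-1$ such triples $(x,y,y')$. Therefore
\begin{equation}\label{labelCount}
e'\lessapprox jn+\sum_{y,y'}|M(y,y')|.
\end{equation}
There are $\lesssim jn$ pairs $(y,y')$ in a common part, so those with $|M(y,y')|\leq st^b$ contribute $\lesssim jn$ to the sum.

Now suppose that $|M(y,y')|>st^b$, and let $x_1\in M(y,y')$. We have $y,y'\notin Y_0$, and $S_{x_1}\neq\RR^b$ since $S_{x_1}$ crosses a region. Lemma \ref{isolateLem} gives $x_2,\ldots,x_b\in M(y,y')$ such that $y$ and $y'$ are isolated points of $\bigcap_iS^\CC_{x_i}$. In particular, they lie in different components of $\bigcap_iS_{x_i}$.

Let $\omega$ be the common region of $y$ and $y'$, and let $K_i$ be the sheet in the label of $(x_i,y)$. Then $\omega$ is connected, it lies in the shadow of every $K_i$, and
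\[
y,y'\in\omega\cap K_1(x_1)\cap\cdots\cap K_b(x_b).
\]
By Lemma \ref{sheetLem}, the tuple $(x_1,\ldots,x_b)$ must be bad.

We have assigned a bad tuple to each such triple $(x_1,y,y')$. The tuple determines $x_1$. By B\'ezout's inequality, $\bigcap_iS^\CC_{x_i}$ has at most $t^b$ isolated points, so the tuple also determines $(y,y')$ up to $t^{2b}$ choices. By \eqref{badTuples}, these triples contribute $\lessapprox jn$ to \eqref{labelCount}. Thus $e'\lessapprox jn$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainThm}]
If $m^\lambda\leq n\leq m^b$, then $j=(m^b/n)^{1/(2b-1)}$ lies in $[1,m^{1/q}]$. The product $jn$ equals \eqref{linearBound}, so Proposition \ref{keyProp} gives the first bound.

Suppose that $m^{1/a}\leq n\leq m^\lambda$. Define
\[
\rho=(m^\lambda/n)^{\frac1{a\lambda-1}},\qquad m_1=m/\rho^a=(n^a/m)^{\frac{1}{a\lambda-1}},\qquad n_1=n/\rho=m_1^\lambda.
\]
All three numbers are at least $1$. Apply Lemma \ref{partitionLem} to $X$ with $k=1$ and parameter $\rho$. By Lemma \ref{containedLem} with the roles of $X$ and $Y$ exchanged, there are $\lessapprox n\rho^{a-1}+m$ edges $(x,y)$ for which $\{f(\cdot,y)=0\}$ contains the region of $x$. Note that $n\rho^{a-1}=m\,m_1^{\lambda-1}\geq m$, since $\lambda\geq1$.

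For every other edge, $\{f(\cdot,y)=0\}$ crosses the region of $x$. There are $\lessapprox n\rho^{a-1}=\rho^an_1$ pairs consisting of a point $y$ and a part whose region is crossed in this way. Split each part into $\lesssim1$ sets of size at most $m_1$, and split the points $y$ paired with it into as few sets of size at most $n_1$ as possible. This covers the remaining edges by $\lessapprox\rho^a$ induced subgraphs. Proposition \ref{keyProp} applies to each of them with $j=m_1^{1/q}$. Hence
\[
e(G)\lessapprox\rho^an_1m_1^{1/q}=m\,m_1^{\lambda-1+1/q}.
\]
Finally, \eqref{exponents} gives
\[
\frac{\lambda-1+1/q}{a\lambda-1}=\frac{(b-1)(q-2)}{(ab-1)(q-2)+a-2}=\theta.\qedhere
\]
\end{proof}

Corollary \ref{balancedCor} is the second bound with $a=b=d$ and $m=n$.

\section{Improvements for planes}

For planes in $\RR^3$, the degenerate families can be counted with the incidence geometry of lines. We use the Guth--Katz theorem \cite{GK} in the following form; see also \cite{SS}.

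\begin{thm}\label{GKThm}
Given $n$ points and $L$ lines in $\RR^3$, with at most $B$ of the lines in any plane, the number of incidences is
\[
O(n^{1/2}L^{3/4}+n^{2/3}L^{1/3}B^{1/3}+n+L).
\]
\end{thm}

We also use the Szemer\'edi--Trotter theorem \cite{ST}: $u$ points and $L$ lines in a plane have $O((uL)^{2/3}+u+L)$ incidences. Equivalently, $O(u^2/k^3+u/k)$ lines contain at least $k\geq2$ of the points.

\begin{proof}[Proof of Theorem \ref{planesThm}]
Put $\nu=n^{3/17}$. We may assume that $n$ is large in terms of $s$.

While some plane $H\subset\RR^3$ contains more than $n/\nu$ of the remaining points, remove those points. There are at most $\nu$ rounds. Consider a round that removes $u$ points. Each given plane other than $H$ meets $H$ in a line or not at all. A line that arises from at least $s$ planes contains fewer than $s$ points, so such lines account for at most $sn$ incidences. By the Szemer\'edi--Trotter theorem, the other lines account for $\lesssim(un)^{2/3}+n$, and $H$ itself accounts for at most $n$. By H\"older's inequality, all rounds together lose
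\[
\lesssim\nu^{1/3}n^{4/3}+\nu n\lesssim n^{25/17}
\]
incidences. Let $X$ be the set of surviving points.

For $k\geq\nu$, let $L_k$ be the number of lines containing between $k$ and $2k$ points of $X$. Any plane contains at most $B\lesssim n^2\nu^{-2}k^{-3}+n\nu^{-1}k^{-1}$ of these lines. They have at least $kL_k$ incidences with $X$, and $k$ is large. Rearranging Theorem \ref{GKThm} gives
\[
kL_k\lesssim \frac{n^2}{k^3}+n\Big(\frac Bk\Big)^{1/2}+n\lesssim\frac{n^2}{\nu^3}+\frac{n^{3/2}}{\nu^{3/2}}+n\lesssim n^{25/17}.
\]
Each of these lines lies in fewer than $s$ of the given planes. Discard every incidence $(x,\Pi)$ such that $x\in\ell\subset\Pi$ for some line $\ell$ containing at least $\nu$ points of $X$. Summing over dyadic $k$, we lose $\lesssim n^{25/17}\log n$ incidences. In the remaining graph, any two planes have fewer than $\nu$ common neighbors.

After a rotation no plane is vertical, so we may identify the planes with a set $Y\subset\RR^3$. Apply Lemma \ref{partitionLem} to $Y$ with $k=1$ and parameter $D=n^{4/17}$. Discard the $\lessapprox nD^2$ edges described in Lemma \ref{containedLem}, and label each remaining edge $(x,y)$ by $x$ and the part containing $y$. There are $\lessapprox nD^2$ labels. There are $\lesssim n^2/D^3$ pairs of distinct planes in a common part, and each pair has fewer than $\nu$ common neighbors. As in \eqref{labelCount}, the number of remaining edges is
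\[
\lessapprox nD^2+\nu n^2/D^3=2n^{25/17}.\qedhere
\]
\end{proof}

\section{Graphs defined by inequalities}

If hyperplanes are thickened to slabs, their intersections no longer consist of isolated points, and Lemma \ref{isolateLem} has no analogue. We finish by showing that the power saving really is lost.

\begin{proof}[Proof of Theorem \ref{slabThm}]
Choose $n$ independent uniform points in $[1,2]^d$. Given $s$ of them, consider a simplex of largest volume that they span. The other $s-d-1$ points have barycentric coordinates in $[-1,1]$ with respect to this simplex. They therefore lie in a set determined by the simplex, whose volume is $O_d(1)$ times that of the simplex. So the probability that the $s$ points span no simplex of volume greater than $v$ is $\lesssim v^{s-d-1}$.

Take $v=c_1n^{-s/(s-d-1)}$, with $c_1>0$ small. By the union bound, there is a set $X\subset[1,2]^d$ of $n$ points, any $s$ of which span a simplex of volume greater than $v$. Let $Y$ be a second copy of $X$.

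Put $w=c_2v^{2/(d+1)}$, with $c_2>0$ small. All the products $x\cdot y$ lie in $[d,4d]$. By pigeonholing, there is a number $\mu\in[d,4d]$ such that $\gtrsim wn^2$ pairs $(x,y)\in X\times Y$ satisfy
\[
-w\leq x\cdot y-\mu\leq w.
\]
These inequalities define a graph of complexity $2$ with the required number of edges.

Suppose that it contains a $K_{s,s}$. On the two sides of this subgraph, choose simplices $x_0,\ldots,x_d$ and $y_0,\ldots,y_d$ of volume greater than $v$. The matrix $(x_i\cdot y_j-\mu)_{i,j}$ is the product of the matrix with rows $(x_i,1)$ and the matrix with columns $(y_j,-\mu)$. Hence
\[
v^2\leq\big|\det(x_i\cdot y_j-\mu)_{i,j}\big|\leq(d+1)!\,w^{d+1}=(d+1)!\,c_2^{d+1}v^2,
\]
which is impossible when $c_2$ is small.
\end{proof}

\end{document}
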